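\documentclass[11pt,leqno]{amsart}
\usepackage[letterpaper,textwidth=6.1in,textheight=8.8in,centering]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\g}{\mathfrak g}
\newcommand{\gh}{\mathfrak h}
\newcommand{\tg}{\widetilde{\mathfrak g}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\vac}{\mathrm{vac}}
\title[Quantum KdV Spectra and Affine Opers]{Quantum KdV Spectra, Tau Functions, and Langlands Dual Affine Opers}
\author{Claude}
\date{Autonomous unpublished manuscript}
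\begin{document}

\begin{abstract}
Feigin and Frenkel conjectured that the spectrum of the quantum KdV system of an untwisted affine Lie algebra is described by opers for the Langlands dual affine algebra. We construct the oper of an arbitrary eigenvalue, for every simple Lie algebra. For generic coupling in a range where the screening integrals converge, and for generic momentum, each joint eigenvalue of the Baxter operators at level $N$ consists of the connection coefficients of a unique oper. This oper has $N$ apparent singularities, counted with multiplicity, and the eigenvalues are entire in the spectral parameter. In types $B$, $C$, $F$, $G$ we obtain the opers of the excited states, which were known not to exist in the previously studied form. The singular points are the zeros of a tau function. We prove that it is a polynomial of degree $N$ by locating its poles in the momentum, and we obtain a product formula for its zeros. We do not prove that every oper of this form comes from an eigenvalue.
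\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{From transfer matrices to affine opers}

The quantum KdV system of a simple Lie algebra $\g$ is a commuting family of operators on a bosonic Fock module. Its transfer matrices are traces of an ordered exponential of the screening currents of the affine algebra $\widehat\g$ \cite{BLZ2,BLZ3,BHK,FF,FH2}. They are all expressed through the Baxter operators $Q_1(u),\dots,Q_r(u)$, where $r$ is the rank. The spectral problem is to find the joint eigenvalues of these operators.

The ODE/IM correspondence predicts that the eigenvalues are connection coefficients of linear differential equations. For $\mathfrak{sl}_2$ the equation of the vacuum was found in \cite{DT,BLZ4}, and equations for the excited states were proposed in \cite{BLZ5}. Feigin and Frenkel extended the prediction to all types \cite{FF}. In their conjecture, refined in \cite{FH2}, the equations are opers for the Langlands dual affine algebra ${}^L\widehat\g$. A state of level $N$ should give an oper with $N$ additional singular points, around which the monodromy is trivial.

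The main evidence is that both sides satisfy the $QQ$-system \cite{MRV1,MRV2,FH2,MR}. This system has too many solutions to identify an eigenvalue with a connection coefficient. Outside type ADE there is a further difficulty: Masoero and Raimondo proved that the opers studied so far admit no additional singular points \cite{MR}. In this paper we start from an eigenvalue and construct its oper, in every type and at every level.

\subsection{The opers of the excited states}\label{sec:intro-opers}

We denote the Coxeter number, dual Coxeter number, and lacing number of $\g$ by $h$, $h^\vee$, and $d$, and put $H=dh^\vee$. The model depends on a coupling $\kappa$ and a momentum $\ell$ in the Cartan subalgebra $\gh$. We assume
\[
 0<\kappa<\frac1{2d},\qquad q=e^{\pi i\kappa}.
\]
For $\mathfrak{sl}_2$, $\kappa$ is the parameter $\beta^2$ of \cite{BLZ2}. The momentum is \emph{generic} if $1,\kappa,(\alpha_1,\ell),\dots,(\alpha_r,\ell)$ are linearly independent over $\mathbb Q$. The level $N$ subspace $\F_N$ of the Fock module has dimension $\mathsf P(N)$, the number of $r$-colored partitions of $N$. The Baxter operators on $\F_N$ are power series in $u$ with constant term $1$; we recall their definition in Section~\ref{sec:baxter}.

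The algebra ${}^L\widehat\g$ is realized by twisted loops in a simply-laced algebra $\tg$. Its positive Chevalley generators are $e_1,\dots,e_r\in{}^L\g$ and $e_0=z^{1/d}\bar e_0$. We put $e=e_1+\dots+e_r$. The Kostant slice of ${}^L\g$ is $e+\sum_j\C p_j$, where $p_j$ has principal degree $1-m_j$ and $2=m_1\le\dots\le m_r=h$. We normalize $p_1$ by $(e,p_1)=1$. Our opers have the form
\begin{equation}\label{eq:oper}
 \mathcal L=z\partial_z+e+v(a)+z^{1/d}\bar e_0,\qquad
 v(a)=\sum_{j=1}^rv_j(a)p_j,\qquad a=uz^\kappa .
\end{equation}
A \emph{formal oper of momentum $\ell$} is such an operator with $v_j\in\C[[a]]$ and $e+v(0)$ conjugate to $e+\ell$. We write $D=\kappa a\partial_a$.

\begin{definition}\label{def:KdV}
For a constant $c\ne0$, put $v^{\vac}(a)=v(0)+c\,a\,p_r$. A formal oper is a \emph{KdV oper of level $N$} if the following conditions hold.
\begin{enumerate}[label=(\alph*)]
\item The function $v$ is rational, and $v-v^{\vac}$ is bounded at $a=\infty$.
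\item The finite poles of $v$ are the zeros of a polynomial $\tau$ of degree $N$, with $\tau(0)=1$ and
\[
 v_1-v_1^{\vac}=(1-HD)D\log\tau .
\]
\item For every $u\ne0$, the monodromy of $\mathcal L$ around each of these poles is trivial.
\end{enumerate}
\end{definition}

In the coordinate $a$, the last term of \eqref{eq:oper} is $\lambda a^{k}\bar e_0$, with $k=1/(d\kappa)$ and $\lambda=u^{-k}$. Thus $\mathcal L$ has the shape proposed in \cite{FF}: a rational ${}^L\g$-oper together with a term containing the affine generator and the spectral parameter.

In a fundamental representation of $\tg$, the equation $\mathcal L\Phi=0$ has a solution $\Phi_j$ that decays fastest as $z\to\infty$ in $0<\arg z<\pi$. The dual equation has a Frobenius solution $\chi_j$ attached to the highest weight. Their pairing $\mathcal Q_j(u)=\langle\chi_j,\Phi_j\rangle$ does not depend on $z$. The \emph{$Q$-functions} of the oper are
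\begin{equation}\label{eq:Qfun}
 Q_i(u)=\mathcal Q_{j(i)}(q^{n_i}u)/\mathcal Q_{j(i)}(0),\qquad 1\le i\le r,
\end{equation}
where the vertices $j(i)$ and the integers $n_i$ depend only on $\g$. For a formal oper they are defined as formal series in Section~\ref{sec:formal}.

\begin{theorem}\label{thm:main}
Let $\g$ be any simple Lie algebra. For all but countably many $\kappa\in(0,1/(2d))$ there is a constant $c\ne0$ such that the following holds for every generic $\ell$ and every $N\ge0$.

Each joint eigenvalue $(Q_i(u))$ of the Baxter operators on $\F_N$ is the tuple of $Q$-functions of exactly one formal oper of momentum $\ell$. This oper is a KdV oper of level $N$. The series $Q_i(u)$ are entire, and they are the connection coefficients \eqref{eq:Qfun} of the differential equation $\mathcal L\Phi=0$.
\end{theorem}

The proof also determines the product of all singular points at a given level. We write $(\alpha,\alpha)=2d_\alpha$ for a root $\alpha\in\Delta$, with $d_\alpha\in\{1,d\}$.

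\begin{theorem}\label{thm:product}
In the setting of Theorem~\ref{thm:main}, let $a_{\nu,1},\dots,a_{\nu,N}$ be the zeros of $\tau$ for the eigenvalue $\nu$. The product over the $\mathsf P(N)$ eigenvalues, counted with multiplicity, is
\[
 \prod_\nu\prod_{k=1}^Na_{\nu,k}
 =C_N\prod_{\alpha\in\Delta}\ \prod_{n,m\ge1}
 \bigl((\alpha,\ell)+n\kappa d_\alpha-m\bigr)^{m\,\mathsf P(N-nm)},
\]
where $C_N\ne0$ does not depend on $\ell$.
\end{theorem}

\subsection{Continuation in the momentum}

Any tuple of formal series with constant term $1$ consists of the $Q$-functions of a formal oper. The difficulty is to show that the oper of an eigenvalue is rational. We therefore apply this inverse map to the Baxter operators themselves, and study the resulting matrix-valued tau function $\tau=\sum\tau_na^n$ as $\ell$ moves along a line $\ell+t\xi$.

Each $\tau_n$ turns out to be rational in $t$ and to decay like $t^{-hn}$. Its poles lie at the zeros of the product in Theorem~\ref{thm:product}. Their number is finite because a screening operator cannot map to a negative level. Their orders are bounded independently of $n$ because root vectors act nilpotently in an integrable module. Hence $\tau_n=0$ for large $n$. The number of poles exactly balances the rate of decay, and this determines the degree of $\tau$ and the behavior of the oper at infinity.

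\subsection{Relation to previous work}

Bazhanov, Lukyanov, and Zamolodchikov identified the $\mathfrak{sl}_2$ vacuum eigenvalue by using its analyticity in the momentum \cite{BLZ4}; this idea is our starting point. For the excited states of $\mathfrak{sl}_2$, Conti and Masoero studied the potentials and the Bethe equations at large momentum \cite{CM1,CM2}, and Masoero and Ruzza treated the free-fermion point \cite{MRu}. The analytic theory of the Feigin--Frenkel--Hernandez opers is developed in \cite{MRV1,MRV2,MR}. Zeitlin relates their central connection matrices to $(G,q)$-opers and $q$-characters \cite{Ze}. There the identification with a transfer-matrix eigenvalue is conditional on an equality of $Q$-functions, which is the kind of statement proved here.

Our opers differ from those of \cite{MR,Ze} in two respects. First, their singular points are fixed in $a=uz^\kappa$ rather than in $z$. In type ADE the vacuum operators agree, and the two descriptions of the excited states should be exchanged by the duality conjectured in \cite{FH2}. We do not prove this duality. Second, outside ADE the term $c\,a\,p_r$ is not proportional to $\bar e_0$, whereas in \cite{MR,Ze} both terms lie along the affine generator. For this reason the nonexistence theorem of \cite{MR} does not apply.

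Several tools are taken from earlier work. The description of nonlocal Hamiltonians by singular vectors is in \cite{FF}. The derivation of the $QQ$-system from subdominant solutions follows \cite{DDMST,MRV1,MRV2}. The dressing construction is that of \cite{DS}, and our B\"acklund transformations are the reproduction procedure of \cite{MV}. Controlling a function by its poles at the Kac zeros recalls the recursion for conformal blocks \cite{Za}. A product formula similar to Theorem~\ref{thm:product}, for the $\mathfrak{sl}_2$ reflection operator, appears in \cite{KL}.

Theorem~\ref{thm:main} is the direction of the Feigin--Frenkel conjecture that goes from eigenvalues to opers. We do not show that the joint spectrum is simple or that every KdV oper occurs.

\subsection{Organization of the paper}

Section~2 collects the Lie-theoretic facts. Section~3 determines the poles and asymptotics of the Baxter operators in the momentum. Section~4 inverts the map from formal opers to $Q$-functions. Section~5 introduces the tau function and describes it near a resonance. Section~6 proves the two theorems.

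\section{Lie-theoretic setup}

This section fixes the conventions and proves a spectral gap for the cyclic element of ${}^L\widehat\g$. From now on $q$ is transcendental; in particular, $\kappa$ is irrational. Two further countable sets of couplings will be excluded in Propositions~\ref{prop:quantum-large} and~\ref{prop:WKB}.

\subsection{Momenta and resonances}

We identify $\gh$ with its dual. The notation $W,w_0,\rho,\omega_i,\theta$ has its usual meaning, $I=\{1,\dots,r\}$, $\alpha_0=\delta-\theta$, $d_i=d_{\alpha_i}$, and $q_i=q^{d_i}$. An affine root is paired with $\gh$ through its finite part. The root $\delta$ is a sum of $h$ simple roots, and the corresponding numbers $d_i$ add up to $H$. We put
\[
 \vartheta=h-\kappa H,\qquad \xi=\sum_{\alpha>0}\alpha/d_\alpha,\qquad \ell_t=\ell+t\xi .
\]
The element $\xi$ is strictly dominant, lies in the coroot lattice, and satisfies $w_0\xi=-\xi$.

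A momentum $\ell$ has the \emph{resonance} $(\alpha,n,m)$, with $\alpha\in\Delta$, $n\ge1$, and $m\in\Z$, if
\[
 (\alpha,\ell)+n\kappa d_\alpha=m .
\]
Let $\ell$ be generic. If two roots $\alpha,\alpha'$ have pairings with $\ell_t$ in $\mathbb Q+\mathbb Q\kappa$, then so does $(\alpha',\xi)\alpha-(\alpha,\xi)\alpha'$ with $\ell$, and hence $\alpha'=\pm\alpha$. Thus each point of the line $\ell_t$ has at most one resonance, and at a resonant point no root has a rational pairing with $\ell_t$. All but countably many points of the line are generic. At a fixed level $N$, a resonant point with $m\ge1$ and $nm\le N$ is called a \emph{Kac point}. There are finitely many of them.

\subsection{The dual affine algebra and its cyclic element}

The Cartan subalgebra of ${}^L\widehat\g$ is $\gh\oplus\C\delta\oplus\C z\partial_z$. The last two vectors are isotropic and orthogonal to $\gh$, with $(z\partial_z,\delta)=1$. The Chevalley generators satisfy
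\[
 [e_i,f_j]=\delta_{ij}\alpha_i,\qquad [y,e_i]=d_i^{-1}(\alpha_i,y)e_i,\qquad (e_i,f_i)=d_i .
\]
A real root $\beta$ of $\widehat\g$ is therefore a coroot of ${}^L\widehat\g$, and the corresponding root is $\beta/d_\beta$.

Modulo $\delta$, the derived algebra is the loop algebra $\bigoplus_k\tg_kz^{k/d}$. Here $\tg_k$ is the $e^{2\pi ik/d}$-eigenspace of a diagram automorphism $\sigma$ of order $d$. The algebra $\tg$ equals $\g$ in type ADE, and has type $A_{2r-1},D_{r+1},E_6,D_4$ for $\g$ of type $B_r,C_r,F_4,G_2$. In each case it has $rH$ roots. The $\sigma$-orbits of its vertices are indexed by $I$, and the orbit $i$ consists of $d_i$ pairwise nonadjacent vertices. We write $\widetilde V_j$, $\widetilde\omega_j$, $\widetilde\alpha_j$ for its fundamental representations, fundamental weights, and simple roots.

The principal grading is given by $Hz\partial_z+\rho$. Up to a scalar, multiplication by $z$ is the only endomorphism of the adjoint loop module of degree $H$. We can therefore scale $\bar e_0$ so that it preserves the real form generated by the Chevalley generators. We put
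\[
 \widehat e=e+e_0,\qquad \Lambda=e+\bar e_0,\qquad x=z^{1/H}.
\]
Conjugation by $x^\rho$ takes $\widehat e$ to $x\Lambda$; we call this the \emph{principal gauge}. The element $\Lambda$ is regular semisimple. The loop algebra is the direct sum of the kernel and the image of $\ad\widehat e$, and the kernel is abelian and has no component of degree zero \cite[Chapter~14]{Ka}. In particular, $\gh\subset[\Lambda,\tg]$.

\begin{lemma}\label{lem:gap}
For $y\in\{0,\xi\}$ and $x^H\notin\R$, no root takes a purely imaginary value on $y+x\Lambda$. Hence this element has in each $\widetilde V_j$ a simple eigenvalue of strictly greatest real part.
\end{lemma}
\begin{proof}
Suppose $s\in i\R\setminus\{0\}$ is an eigenvalue of $\ad(y+\widehat e)$ at some $z\ne0$. Put $R=(s-\ad y)^{-1}$. The components of an eigenvector in principal degrees $0,\dots,H-1$ satisfy $X_k=R[\widehat e,X_{k-1}]$ for $k>0$. Thus $X_0\ne0$ and $X_0=zBX_0$, where $B\in\operatorname{End}\gh$ is defined by
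\[
 zB=s^{-1}\ad\widehat e\,(R\ad\widehat e)^{H-1}.
\]
Transposition with respect to the invariant form, followed by complex conjugation, changes the sign of each of these $2H$ factors. Hence $B$ is Hermitian, and $z$ is real.

It remains to exclude the value zero. For $y=0$ this follows from the regularity of $\Lambda$. For $y=\xi$, let $F(s,x)$ be the product of $s$ minus the values of the roots on $\xi+x\Lambda$. It is a polynomial with $F(0,0)\ne0$. If $F(0,x_0)=0$, Rouch\'e's theorem gives a zero of $F(s,\cdot)$ near $x_0$ for each small imaginary $s$. Thus $x_0^H\in\R$.
\end{proof}

On the sector $\Sigma_k=\{\pi k<\arg z<\pi(k+1)\}$, the real part of $x\Lambda$ stays in one Weyl chamber of the centralizer of $\Lambda$. Let $\psi_j^{(k)}\in\widetilde V_j$ be the highest-weight vector for this chamber, and $\nu_j^{(k)}$ its $\Lambda$-eigenvalue. Let $J_k$ be the set of simple roots of the chamber of $\Sigma_{k-1}$ whose real parts vanish on the wall $\arg z=\pi k$.

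\begin{lemma}\label{lem:walls}
The vertices of $J_k$ are pairwise nonadjacent, and $J_{k+2}=\sigma J_k$. A vertex of the orbit $i$ belongs to $J_k$ for $k$ in exactly one residue class modulo $2d_i$.
\end{lemma}
\begin{proof}
The symmetry $\widehat e(e^{2\pi i}z)=\sigma\widehat e(z)$ gives $J_{k+2}=\sigma J_k$. Let $N_k\ge|J_k|$ be the number of positive roots that become imaginary on the wall $k$. During a full turn of $x$ there are $2H$ walls, and each of the $rH$ roots becomes imaginary twice. Thus $N_0+N_1=r$. Every vertex $j$ lies in some $J_k$, since otherwise $\nu_j^{(k)}$ would be constant and $\operatorname{Re}(x\nu_j)$ would be positive for both $x$ and $-x$. So $J_0\sqcup J_1$ contains exactly one vertex of each orbit, and $N_k=|J_k|$.
\end{proof}

\subsection{$q$-characters and reflections}

We use the conventions of \cite{FH1} for the quantum loop algebra $U_q(\widehat\g)$. Its positive generators $E_0,\dots,E_r$ generate a subalgebra $U$, and their coproduct is $E_i\otimes1+K_i\otimes E_i$. The fundamental module $V_i(b)$ has highest monomial $Y_{i,b}$, and $V_i=V_i(1)$. The Grothendieck ring is commutative and is generated by the $V_i(b)$ \cite{FR}. The $q$-character of any module is, for each $i$, a polynomial in $Y_{j,b}^{\pm1}$, $j\ne i$, and $Y_{i,b}(1+A_{i,bq_i}^{-1})$. The lowest monomial of $V_i$ is $Y_{i^*,q^H}^{-1}$, where $\omega_{i^*}=-w_0\omega_i$ \cite{FM}.

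Let $Q=(Q_i(u))$ be a tuple of series with constant term $1$ over a commutative algebra. We write $Q_{i,n}$ for their coefficients, and $\ev_V(\ell;Q)$ for the $q$-character of $V$ after the substitution
\[
 Y_{i,b}\longmapsto e^{-2\pi i(\omega_i,\ell)}\,Q_i(bq_i^{-1}u)/Q_i(bq_iu).
\]
For generic $\ell$, put $\zeta=e^{\pi i(\alpha_i,\ell)}$ and define $\widetilde Q_i$ by the $QQ$-relation
\begin{equation}\label{eq:QQ}
 \zeta Q_i(q_iu)\widetilde Q_i(q_i^{-1}u)-\zeta^{-1}Q_i(q_i^{-1}u)\widetilde Q_i(q_iu)
 =(\zeta-\zeta^{-1})\Pi_i(u).
\end{equation}
Here $\Pi_i(u)$ is the product, over the neighbors $j$ of $i$, of $Q_j(u)$, $Q_j(q^{-1}u)Q_j(qu)$, or $Q_j(q^{-2}u)Q_j(u)Q_j(q^2u)$, according as $-(\alpha_i,\alpha_j)/d_i$ is $1$, $2$, or $3$. The \emph{reflection} $s_i$ replaces $\ell$ by $s_i\ell$ and $Q_i$ by $\widetilde Q_i$, and keeps the other series.

\begin{lemma}\label{lem:qMiura}
\begin{enumerate}[label=(\alph*)]
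\item The series $\ev_V(\ell;Q)$ is invariant under reflections.
\item The coefficient of $u^n$ in $\ev_{V_i}(\ell;Q)$ is $\sum_j(G_n)_{ij}Q_{j,n}$ plus a polynomial in the lower coefficients. Up to a nonzero constant,
\[
 \det G_n=\prod_{\alpha>0}\mathsf s(\alpha,\ell),\qquad
 \mathsf s(\alpha,\ell)=\sin\pi\bigl((\alpha,\ell)+n\kappa d_\alpha\bigr).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The value of $Y_{i,q_i^{-1}}(1+A_{i,1}^{-1})$ is an $s_i$-invariant factor times
\[
 \frac1{Q_i(u)}\left(\frac{\zeta Q_i(q_i^2u)}{\Pi_i(q_iu)}+\frac{\zeta^{-1}Q_i(q_i^{-2}u)}{\Pi_i(q_i^{-1}u)}\right).
\]
Comparing \eqref{eq:QQ} at $q_iu$ and $q_i^{-1}u$ shows that this is unchanged under $(\zeta,Q_i)\mapsto(\zeta^{-1},\widetilde Q_i)$. This proves (a).

By \eqref{eq:QQ}, $\partial\widetilde Q_{i,n}/\partial Q_{i,n}=\mathsf s(\alpha_i,\ell)/\mathsf s(\alpha_i,s_i\ell)$. The chain rule and (a) show that $\det G_n/\prod_{\alpha>0}\mathsf s(\alpha,\ell)$ is $W$-invariant. It has no poles, because $w_0$ moves each possible polar hyperplane to one on which the denominator does not vanish identically. The frequencies of $\det G_n$ lie in the convex hull of $W\rho$, and the coefficient of $e^{-2\pi i(\rho,\ell)}$ is $\prod_i(q_i^{-n}-q_i^n)$. The quotient is therefore a nonzero constant.
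\end{proof}

\section{Baxter operators as functions of the momentum}\label{sec:baxter}

In this section we define the Baxter operators and establish the two properties used later. Their residues factor through screening operators, and at large momentum they differ from the vacuum eigenvalue by a quadratic Hamiltonian.

\subsection{Screening integrals and transfer matrices}

The Fock module $\F=\bigoplus\F_N$ is generated by modes $b_n(y)$, $n\ne0$, $y\in\gh$, with $[b_n(y),b_m(y')]=n\kappa(y,y')\delta_{n+m,0}$. We put $\phi_y(x)=\sum_{n\ne0}b_{-n}(y)e^{inx}/n$. For a word $\mathbf i=(i_1,\dots,i_M)$ in $\{0,\dots,r\}$, write $\beta_k=\alpha_{i_k}$, $\gamma=\sum\beta_k$, and $E_{\mathbf i}=E_{i_1}\cdots E_{i_M}$. Up to a phase depending only on $\gamma$, the ordered integral of the screening currents is
\[
 J_{\mathbf i}(\ell)=\int_{2\pi>x_1>\dots>x_M>0}
 \prod_{k<l}\Bigl(2\sin\frac{x_k-x_l}2\Bigr)^{\kappa(\beta_k,\beta_l)}
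 e^{i\sum x_k(\beta_k,\ell+\kappa\gamma/2)}
 :\!e^{\sum\phi_{\beta_k}(x_k)}\!:\,dx .
\]
Its matrix elements converge. Indeed, by Onsager's electrostatic inequality, the product is at most $C\prod_k\delta_k^{-\kappa d}$, where $\delta_k$ is the distance from the $k$th point to its nearest neighbor. This is at most a constant times the product of the successive gaps raised to the power $-2\kappa d>-1$.

For a linear functional $S$ on the weight space $U_\gamma$, put $\mathcal I(S,\ell)=\sum_{\mathbf i}S(E_{\mathbf i})J_{\mathbf i}(\ell)$. We call $S$ \emph{cyclic at $\ell$} if
\[
 S(XE_i)=e^{2\pi i(\alpha_i,\ell+\kappa\gamma/2)}S(E_iX)
\]
for all $X$ and $i$. The shuffle product of two functionals is
\[
 (S*S')(E_{\mathbf i})=\sum_{K\subset\{1,\dots,M\}}
 q^{\frac12\sum_{k\in K,\,l\notin K}\operatorname{sgn}(l-k)(\beta_k,\beta_l)}
 S(E_{\mathbf i|K})\,S'(E_{\mathbf i|K^c}).
\]
Up to a power of $q$, it is $S'\otimes S$ applied to the coproduct, with the Cartan generators moved to the right and omitted. It has no zero divisors, since Lusztig's form identifies it with multiplication in the domain $U$ \cite{Lu}.

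\begin{lemma}\label{lem:cyclic}
If $S'$ has weight $\gamma$ and is cyclic at $\ell$, then $\mathcal I(S',\ell)$ maps $\F_N$ to $\F_{N'}$, where $N'=N-(\gamma,\ell)-\kappa(\gamma,\gamma)/2$. If $S$ is cyclic at $\ell+\kappa\gamma$, then $S*S'$ is cyclic at $\ell$ and
\[
 \mathcal I(S,\ell+\kappa\gamma)\,\mathcal I(S',\ell)=\mathcal I(S*S',\ell).
\]
\end{lemma}
\begin{proof}
Cyclicity says that the integrand is a function of a configuration of points on the circle. Rotation by $s$ multiplies its matrix element between levels $N$ and $N'$ by $\exp is\bigl(N'-N+(\gamma,\ell)+\kappa(\gamma,\gamma)/2\bigr)$. This gives the first assertion.

To compute the product, insert $\varrho^{L}$ between the factors, where $L$ is the level and $\varrho<1$. Normal ordering contributes $(1-\varrho e^{i(x'-x)})^{\kappa(\beta,\beta')}$ for each pair of points from different factors. Onsager's inequality allows us to let $\varrho\to1$ under the integral. The limit has the phase $q^{\pm(\beta,\beta')/2}$ according as $x>x'$ or $x<x'$, and we obtain the shuffle product. Its cyclicity follows by comparing the terms in which the moved letter belongs to the same factor.
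\end{proof}

For a finite-dimensional module $V$, let $Z$ act on its weight space $\mu$ by $e^{-2\pi i(\mu,\ell)}$. The functional $\operatorname{Tr}_V(Z\,\cdot\,)$ on $U_{n\delta}$ is cyclic. We multiply it by $u^n$ and sum over $n$ to obtain a series $t_V(u)$. The \emph{transfer matrix} is $T_V(u)=\mathcal I(t_V(u),\ell)$. Since $t_V*t_{V'}=t_{V'\otimes V}$, the transfer matrices commute and represent the Grothendieck ring on each $\F_N$.

\begin{definition}
The \emph{Baxter operators} are the series $Q_i(u)$ determined by $\ev_{V_i}(\ell;Q)=T_{V_i}(u)$, $i\in I$.
\end{definition}

By Lemma~\ref{lem:qMiura}(b), their coefficients are meromorphic in $\ell$ and lie in the algebra generated by the transfer matrices. The defining equations are the generalized Baxter relations of \cite{FH1}. Thus the $Q_i$ are the normalized transfer matrices of the prefundamental representations, as in \cite{BLZ2,BHK,FH2}.

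We will need a second family, adapted to the opposite chamber. Let $\dagger$ be the transposition on $\F$ given by $b_n\mapsto-b_{-n}$.

\begin{lemma}\label{lem:opposite}
There is a constant $b_*\ne0$ such that the reflections in a reduced word for $w_0$ take $(\ell,Q)$ to $(w_0\ell,Q^-)$, where $Q_i^-(\ell;u)=Q_{i^*}(-\ell;b_*u)^\dagger$.
\end{lemma}
\begin{proof}
Let $V^t$ be the dual space of $V$, with the action twisted by the anti-automorphism that fixes the Chevalley generators and inverts the $K_i$. The substitution $x_k\mapsto2\pi-x_k$ gives $T_V(\ell)^\dagger=T_{V^t}(-\ell)$.

The functor $V\mapsto V^t$ reverses tensor products and sends $V_i(b)$ to $V_{i^*}(c_ib)$ for some constants $c_i$. The module $V_i(q_i^{-1})\otimes V_i(q_i)$ has two composition factors. The smaller one has highest monomial $Y_{i,q_i^{-1}}Y_{i,q_i}A_{i,1}^{-1}$, a product of variables at all neighbors of $i$ \cite{He}. Applying the functor gives $c_j=c_i$ for these neighbors, so all $c_i$ equal one constant $b_*$. The functor therefore acts on $q$-characters by $Y_{i,b}\mapsto Y_{i^*,b_*b}$. It follows that $T_V(\ell)=\ev_V(w_0\ell;Q^-)$. Lemma~\ref{lem:qMiura} now gives the assertion.
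\end{proof}

\subsection{Residues at the resonances}

Under Lusztig's form, the condition defining a singular vector in a Verma module becomes the cyclicity condition \cite[Proposition~3.1.6]{Lu}. More precisely, the functionals of weight $\gamma$ that are cyclic at $\ell$ correspond to the singular vectors of weight $\lambda-\gamma$ in the Verma module of critical level whose highest weight has finite part $\lambda=-\rho-\ell/\kappa$. Cyclicity depends only on the numbers $e^{2\pi i(\alpha_i,\ell)}$. We use two standard consequences.

\begin{lemma}\label{lem:singular}
Consider the momenta with $(\alpha,\ell)+n\kappa d_\alpha\in\Z$.
\begin{enumerate}[label=(\alph*)]
\item For each of them, and each positive real root $\beta$ with finite part $\alpha$, there is a nonzero cyclic functional of weight $n\beta$.
\item For a dense set of them, the cyclic functionals of weight $n\delta$ form a space of dimension at most $\mathsf P(n)$.
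\end{enumerate}
\end{lemma}
\begin{proof}
Since a root is primitive in the root lattice, these momenta form a connected hypersurface in the torus with coordinates $e^{2\pi i(\alpha_i,\ell)}$. It is the image of the Kac--Kazhdan hyperplane $(\lambda+\rho,\alpha)=nd_\alpha$.

By the quantum Shapovalov determinant formula \cite[4.1.16]{Jo}, the contravariant form at a general point of the Kac--Kazhdan hyperplane for $(\beta,n)$, at arbitrary level, first degenerates in weight $n\beta$. This gives a singular vector there. Existence of a singular vector is a closed condition, so (a) follows.

For (b) it suffices, by semicontinuity, to treat one integral $\lambda$ on the hyperplane. The quantum Verma module specializes to the classical one at $q=1$, and the dimension of the space of singular vectors cannot drop under specialization. The endomorphisms of a classical Verma module at the critical level form a polynomial algebra with $r$ generators in each positive degree \cite[Theorem~9.5.3]{Fr}.
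\end{proof}

\begin{proposition}\label{prop:residue}
On $\F_N$, the coefficients of $Q(\ell_t)$ are holomorphic in $t$ away from the resonances $(\alpha,n,m)$ with $\alpha>0$. At such a resonance, the coefficients of order less than $n$ are holomorphic. Those of order $n$ have at most simple poles, and their residues are multiples of one operator of rank at most $\mathsf P(N-nm)$. If $nm>N$, all coefficients are holomorphic. The same holds for $Q^-$ with $\alpha<0$.
\end{proposition}
\begin{proof}
We solve $\ev_{V_i}(\ell;\mathbf q)=t_{V_i}$ in the shuffle algebra, so that $Q_i=\mathcal I(\mathbf q_i,\ell)$. At the resonance only $\det G_n$ vanishes, and its zero is simple. Hence the residues of the $\mathbf q_{i,n}$ are multiples of one cyclic functional $o$ of weight $n\delta$, and $r-1$ independent linear combinations of the $\mathbf q_{i,n}$ are regular. It suffices to bound the rank of $\mathcal I(o,\ell)$. Since $o$ varies holomorphically along the resonance hyperplane, we may assume that Lemma~\ref{lem:singular}(b) applies.

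Let $\mathcal H\subset U$ be the polynomial algebra generated by the coefficients of the normalized Drinfeld--Cartan currents. The coproduct of such a current is its tensor square plus terms whose first factor has negative finite weight \cite[Proposition~7.1]{Da}. Consequently, restriction to $\mathcal H$ is multiplicative on functionals of finite weight zero. It also kills $S*S'$ whenever $S'$ has positive finite weight.

Let $\Psi_i(u)$ be the character of $\mathcal H$ sending the $j$th current, with variable $s$, to $1-\delta_{ij}us$. The coefficients of the $\Psi_i$ freely generate the graded dual of $\mathcal H$. By the definition of the $q$-character, $t_V$ restricts to $\ev_V(\ell;\Psi)$. Thus $\mathbf q_i$ restricts to $\Psi_i$, independently of $\ell$, and $o$ restricts to zero. The products of the lower coefficients of $\mathbf q$ and the $r-1$ regular combinations give $\mathsf P(n)-1$ cyclic functionals with independent restrictions. The kernel of restriction on cyclic functionals of weight $n\delta$ therefore has dimension at most one.

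By Lemma~\ref{lem:singular}(a), there is a nonzero $S'$ of weight $n\alpha$, cyclic at $\ell$. There is also a nonzero $S$ of weight $n(\delta-\alpha)$, cyclic at $\ell+n\kappa\alpha$, because
\[
 (-\alpha,\ell+n\kappa\alpha)+n\kappa d_\alpha=-m .
\]
The product $S*S'$ is a nonzero element of that kernel, so $o$ is a multiple of it. By Lemma~\ref{lem:cyclic}, $\mathcal I(o,\ell)$ factors through $\F_{N-nm}$. If $nm>N$ the residue vanishes, and the higher coefficients are regular by induction. Lemma~\ref{lem:opposite} gives the statement for $Q^-$.
\end{proof}

\subsection{Large momentum}

For an endomorphism $M$ of $\gh$, let $\Gamma(M)$ be the derivation of $\F$ given by $b_{-k}(y)\mapsto k\,b_{-k}(My)$. The superscript $\vac$ refers to level zero, and $[\,\cdot\,]_n$ denotes the $n$th Taylor coefficient.

\begin{proposition}\label{prop:quantum-large}
There are constants $\mathsf f_{i,n}$ and endomorphisms $M_{i,n}$, independent of $\ell$ and $N$, such that at momentum $\ell_t$, as $t\to\infty$ in $\operatorname{Re}t\ge0$,
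\begin{align*}
 [\log Q_i^{\vac}]_n&=t^{1-n\vartheta}\bigl(\mathsf f_{i,n}+o(1)\bigr),\\
 [\log Q_i-\log Q_i^{\vac}]_n&=t^{-1-n\vartheta}\bigl(\Gamma(M_{i,n})+o(1)\bigr).
\end{align*}
For all but countably many $\kappa$, one has $\mathsf f_{1,1}\ne0$ and $M_{1,1}$ is invertible.
\end{proposition}
\begin{proof}
\emph{The imaginary axis.} Let $t=\pm iy$ with $y\to+\infty$, and let $\mu_0$ be the highest or the lowest weight of $V_i$, respectively. We expand the trace in weight spaces. A coefficient of $e^{2\pi i(\mu_0,\ell_t)}T_{V_i}$ becomes an integral over configurations of points on the circle, with a weight $\mu(x)$ of $V_i$ on each complementary arc. The momentum enters through the factor
\begin{equation}\label{eq:path}
 \exp\Bigl(-i\int_0^{2\pi}(\mu(x)-\mu_0,\ell_t)\,dx\Bigr).
\end{equation}
It decays exponentially in $y$ times the length of the set $\{\mu\ne\mu_0\}$. We work with the normal symbol, in which $\phi_\beta(x)$ is replaced by $(\beta,\phi(x))$ for an $\gh$-valued trigonometric polynomial $\phi$ without constant term.

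Call an arc long if it carries $\mu_0$ and has length greater than $1/y$. Up to an exponentially small error, the long arcs cut the configuration into clusters of length less than $1$. Each cluster has weight $k\delta$ with $k\ge1$. The trace is a product over the clusters, because the weight space $\mu_0$ is a line.

We measure positions in units of $1/y$. A cluster of weight $k\delta$ has $kh$ points, and the sum of $(\beta,\beta')$ over its pairs of points is $-kH$. Its weight is therefore $y^{-k\vartheta}$ times a density that converges as $y\to\infty$, to a limit independent of $\ell$. For a cluster of rescaled length $s$, this density is dominated by $Ce^{-s/C}$ times the integrable singularities described above.

Write $1+g$ for the interaction of two clusters. It is the product of the sine factors between them if they are separated by long arcs, and zero otherwise. Both clusters have finite weight zero. Hence, at rescaled distance $R$,
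\[
 |g|\le C(1+s)^C(1+s')^C(1+R)^{-2}.
\]
Indeed, when $R$ is large compared with $(1+s)(1+s')$, the logarithm of the product is a mixed second difference of size $O(ss'/R^2)$. Otherwise all the distances involved lie between $1$ and a multiple of $(1+s)(1+s')$.

By Mayer's formula, the logarithm of the symbol is a sum over connected graphs of clusters, with a factor $g$ for each edge. At a given order in $u$ there are finitely many graphs. Bounding each by a spanning tree gives an integrable majorant in the relative positions. The remaining overall position contributes a factor $y$.

A cluster depends on $\phi$ through the exponential of $\sum(\beta_k,\phi(x_k))$. This exponent is $O(s/y)$, and $y$ times it converges to a linear function of $\phi'$ at the position of the cluster. By dominated convergence, the part of degree $j$ in $\phi$ of the $u^n$-coefficient of the logarithm is $y^{1-n\vartheta-j}$ times a convergent quantity. It vanishes for $j=1$ by rotation invariance. For $j=2$ the limit has the form $\int(M\phi',\phi')\,dx$, the symbol of a multiple of $\Gamma(M)$.

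In the variable $uy^{-\vartheta}$, the symbol of $T_{V_i}/T_{V_i}^{\vac}$ is thus $1$ plus $y^{-1}$ times a quadratic form, up to $o(y^{-1})$. This proves estimates of the asserted form for $\log T_{V_i}$ on $\F_N$. In $\ev_{V_i}$, all monomials except that of weight $\mu_0$ are exponentially small. The remaining monomial is a single variable $Y^{\pm1}$, so we obtain the estimates for $\log Q_i$ on both imaginary half-axes.

\emph{The half-plane.} The factor \eqref{eq:path} is bounded on the upper or the lower half-plane, according to the choice of $\mu_0$. The resonant values of $t$ of order at most $n$ form a $1$-periodic discrete set. By Lemma~\ref{lem:qMiura}(b) and induction, $Q_{i,n}$ is bounded outside small discs around them. For large $\operatorname{Re}t$ the resonances with $\alpha>0$ have $m>N$, so the discs contain no poles. Thus $Q_{i,n}$ is bounded for $\operatorname{Re}t\ge0$ and $|t|$ large. The Phragm\'en--Lindel\"of theorem extends the bounds from the axis to the half-plane. Lindel\"of's theorem shows that the two boundary limits agree and are attained uniformly.

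\emph{Nondegeneracy.} A cluster of weight $\delta$ on the highest-weight vector of $V_1$ is a word $E_{i_1}\cdots E_{i_{h-1}}E_0$, with a matrix coefficient $c_{\mathbf i}(q)$. Let $\omega_1-\gamma_k$ be its intermediate weights, $s_k$ the gaps, and $P=\sum s_k\gamma_k$. Up to nonzero factors, $\mathsf f_{1,1}$ and $M_{1,1}$ are the total mass and the second moment of $P$ for the measure
\[
 \sum_{\mathbf i}c_{\mathbf i}(q)\,e^{-(P,\xi)}\prod_{k<l}|x_k-x_l|^{\kappa(\beta_k,\beta_l)}\,ds .
\]
These integrals are analytic in $\kappa$, also at $\kappa=0$. There $c_{\mathbf i}$ is a fixed nonzero multiple of the value of $\omega_1$ on the iterated commutator of the corresponding Chevalley generators of $\g$ with the lowest root vector. In the canonical basis of the adjoint representation, these generators act by nonnegative matrices \cite{Ge}. So the $c_{\mathbf i}(1)$ have a common phase, and they are not all zero. For a nonzero term, the $\gamma_k$ form a chain of roots from $\theta$ to $\alpha_1$ and span $\gh$. The mass is therefore nonzero and the second moment is definite at $\kappa=0$.
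\end{proof}

\section{Connection coefficients of formal opers}\label{sec:formal}

In this section we attach $Q$-functions to a formal oper and show that they determine it. We also show that the affine Weyl group acts on opers compatibly with the reflections \eqref{eq:QQ}.

\subsection{Solutions at zero and infinity}

We treat $z$ and $a$ as independent variables. The derivative $z\partial_z$ at fixed $u$ becomes $z\partial_z+D$. A \emph{Miura operator} of momentum $\ell$ is
\[
 \D=D+z\partial_z+\ell+A(a)+\widehat e,\qquad A=\sum_{k\ge1}A_ka^k,\quad A_k\in\gh .
\]
Let $N_-$ be the negative unipotent group of ${}^L\g$. It fixes $\bar e_0$. A unique element of $N_-[[a]]$ takes $\D$ to the form \eqref{eq:oper}, and $v_j$ is a differential polynomial of degree at most $m_j$ in $\ell+A$ \cite{DS}.

For generic $\ell$, every formal oper arises in this way. Indeed, after a constant conjugation, $D+e+v(a)$ has constant term $e+\ell$ and is nonresonant. It is therefore taken to $D+e+\ell$ by a gauge transformation with constant term $1$. The $N_-$-factor in the Gauss decomposition of this transformation gives the Miura form.

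For generic $\ell$ and $w\in W$, the dual equation has a solution
\[
 \chi_{j,w}\in z^{(w\widetilde\omega_j)(\ell)}\,\widetilde V_j^*((z^{1/d}))[[a]],
\]
unique up to a constant. This is because the restriction of $w\widetilde\omega_j$ to $\gh$ has multiplicity one. We write $\chi_j=\chi_{j,1}$.

\begin{lemma}\label{lem:solutions}
For each $j,k$ there is a unique solution $\Phi_j^{(k)}$, a formal series in $a$, which in the principal gauge has on $\Sigma_k$ a coefficientwise asymptotic expansion
\[
 e^{-H\nu x}\Bigl(\psi_j^{(k)}+\sum_{m\ge1}\psi_m(a)x^{-m}\Bigr),\qquad \nu=\nu_j^{(k)} .
\]
The expansion holds on the closed sector. At momentum $\ell_t$ and fixed $z$, the Taylor coefficients of $\Phi_j^{(k)}$ and $\chi_j$ are polynomials in the $A_l$ whose coefficients are meromorphic functions of $t$ of order at most one.
\end{lemma}
\begin{proof}
Modulo $a^{n+1}$, the equation is $x\partial_x\Phi+(Hx\Lambda+B)\Phi=0$. Here $B=H(D+\ell_t-\rho/H+A)$ is a constant matrix of norm $O(1+|t|)$. The recursion for the expansion is
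\[
 H(\Lambda-\nu)\psi_{m+1}=(m-B)\psi_m .
\]
Since $\gh\subset[\Lambda,\tg]$, the diagonal block of $B$ on the $\nu$-eigenspace is $HD$. As $\kappa$ is irrational, the recursion has a unique solution, and
\[
 |\psi_{m+1}|\le C(m+1+|t|)\bigl(1+|t|/(m+1)\bigr)|\psi_m| .
\]
Hence $|\psi_m|/m!\le C^{1+m+|t|}$. The Borel transform $\widehat\psi(s)=\sum\psi_ms^m/m!$ satisfies
\[
 \bigl(H(\Lambda-\nu)-s\bigr)\widehat\psi'+B\widehat\psi=0 .
\]
Its singular points are $H(\nu'-\nu)$ for the other eigenvalues $\nu'$. For $x$ in the closed sector they do not lie on the ray $\bar x\R_+$. On this ray Gronwall's inequality gives $|\widehat\psi|\le(C+C|s|)^{C(1+|t|)}$. The Laplace integral $xe^{-H\nu x}\int e^{-sx}\widehat\psi\,ds$ is the required solution, and it is $\exp O(|t|\log|t|)$.

The solution is unique, since on a ray where $x\nu$ has strictly greatest real part no nonzero solution is smaller than every $x^{-K}e^{-H\nu x}$. This uniqueness argument applies in any representation in which $\nu$ is a simple eigenvalue.

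In the principal gauge, the Frobenius recursion for the coefficient of $x^ma^l$ in $\chi_j$ divides by
\[
 m/H+l\kappa+(\widetilde\omega_j-\mu)(\ell_t-\rho/H),
\]
where $\mu$ is a weight of $\widetilde V_j$. For $l\le n$, the zeros in $t$ lie in a periodic discrete set and give poles of bounded order. Away from them the divisors are bounded below, and they exceed $m/C$ for $m\ge C|t|$. The series is therefore $\exp O(|t|)$ there.
\end{proof}

The pairing $\mathcal Q^{(k)}_{j,w}=\langle\chi_{j,w},\Phi_j^{(k)}\rangle$ is annihilated by $z\partial_z+D$, so it is a series in $u=az^{-\kappa}$. We put $\mathcal Q_j=\mathcal Q^{(0)}_{j,1}$ and fix a vertex $j(i)$ in each orbit.

\subsection{Large momentum}

\begin{proposition}\label{prop:WKB}
Fix $n$ and write $A_k=t^{1-hk}A_k'$. For $|t|$ large in a sector $|\arg t|\le\epsilon_0$, one has $\mathcal Q_j(0)\ne0$ at momentum $\ell_t$, and
\[
 [\log\mathcal Q_{j(i)}]_k=t^{1-k\vartheta}\,\Theta_{i,k}(A_1',\dots,A_k';t),\qquad 1\le k\le n .
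\]
The $\Theta_{i,k}$ are polynomials whose coefficients converge as $t\to\infty$, to limits independent of $\ell$. For all but countably many $\kappa$, the limit is a triangular polynomial automorphism for every $n$.
\end{proposition}
\begin{proof}
Put $x=e^{\pi i/2H}ty$ with $y\in[0,\infty]$, and $A=tB$. The equation for $\chi_j$ becomes
\[
 t^{-1}\Bigl(X+\frac D{1+y}\Bigr)\chi=\chi\Bigl(M+\frac{B+t^{-1}(\ell-\rho/H)}{1+y}\Bigr),
\]
where
\[
 X=\frac{y\partial_y}{H(1+y)},\qquad M=\frac{\xi+e^{\pi i/2H}y\Lambda}{1+y}.
\]
Both $X$ and $M$ are smooth on the compact interval $[0,\infty]$, and $X$ vanishes at its ends. By Lemma~\ref{lem:gap}, $M(y)$ has a simple eigenvalue $\lambda(y)$ of strictly greatest real part, including at the ends. Let $\eta_0,\psi$ be smooth left and right eigenvectors with $\langle\eta_0,\psi\rangle=1$.

We use the following fact. Suppose the spectrum of a smooth matrix $L(y)$ lies in the right half-plane. Then, for each $K$ and for $t$ large in a small sector, $t^{-1}X+L$ has an inverse that is bounded uniformly on $C^K[0,\infty]$. To see this, integrate along the flow of $X$ from the past. In a Lyapunov metric the propagator over time $s$ is $O(e^{-|t|s/C})$. Its derivatives up to order $K$, and those of the flow, lose only a factor $e^{Cs}(1+|t|s)^K$.

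We look for $\chi=e^S\eta$ with $\langle\eta,\psi\rangle=1$ and $(z\partial_z+D)S=t(1+y)\mu$. Pairing the equation with $\psi$ expresses $\mu$ through $\eta$. The remaining equation for $\eta-\eta_0$ has principal part $t^{-1}X+\lambda-M$ on the annihilator of $\psi$. The contraction principle gives its solution at order $a^0$, and the higher orders are linear equations. Thus $\eta$ and $\mu=\sum\mu_ka^k$ exist, and their coefficients are polynomials in the $B_k$, bounded in every $C^K$. As $t\to\infty$, $\mu$ converges in $C^K$ to the perturbed eigenvalue of $M+B/(1+y)$. For $k\ge1$ we take
\[
 S_k=Ht\,y^{-k\kappa H}\int_0^y y^{k\kappa H}(1+y)\mu_k\,\frac{dy}y .
\]
Then $e^S\eta$ is a constant multiple of $\chi_j$, since up to a constant only one solution decays this fast at $y=0$.

We have $\mathcal Q_j=e^S\langle\eta,\Phi_j^{(0)}\rangle$. After division by its exponential, the last pairing has a nonzero limit at $y=\infty$, so $\mathcal Q_j(0)\ne0$. The coefficients of $a^k$ in its logarithm have expansions in integral powers of $1/y$ up to order $K$. Since $u^k=a^kx^{-k\kappa H}$ and $k\kappa H\notin\Z$, comparison of the nonintegral powers gives
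\[
 [\log\mathcal Q_j]_k=Ht\,(e^{\pi i/2H}t)^{k\kappa H}\ \mathrm{f.p.}\!\int_0^\infty y^{k\kappa H}(1+y)\mu_k\,\frac{dy}y .
\]
The finite part is a continuous functional of $\mu_k\in C^K$ for large $K$. As $\mu_k$ is homogeneous of weight $k$ when $B_l$ has weight $l$, the asserted form follows.

The part of the limit that is linear in $A_k'$ is a nonzero multiple of the Mellin transform of $\langle\eta_0,A_k'\psi\rangle$ at $s=k\kappa H$. This transform is meromorphic in $s$. Its residue at $s=0$ is $\widetilde\omega_{j(i)}(A_k')$, since the integrand vanishes at $y=\infty$ by $\gh\subset[\Lambda,\tg]$. These $r$ functionals form a basis of $\gh^*$. The determinant of the linear part is therefore a nonzero meromorphic function of $s$, and it has countably many zeros.
\end{proof}

\subsection{B\"acklund transformations and the $QQ$-system}

For $0\le i\le r$, let $\ell^i$ and $A^i(a)$ be the eigenvalues of $\ad(z\partial_z+\ell)$ and $\ad A(a)$ on $e_i$. Solve
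\begin{equation}\label{eq:Riccati}
 Dy+(\ell^i+A^i)y=\ell^i,\qquad y(0)=1,
\end{equation}
and put $g=\ell^i/y$. Then $Dg=(\ell^i+A^i)g-g^2$, and so
\[
 e^{gf_i}\D e^{-gf_i}=\D-g\alpha_i .
\]
Modulo $\delta$, this is a Miura operator of momentum $s_i\ell$, where $s_0\ell=\ell+\ell^0\theta$. This \emph{B\"acklund transformation} is an involution. By \eqref{eq:Riccati}, it is polynomial in the $A_k$, and its only poles in the momentum are at $\ell^i+n\kappa=0$, $n\ge1$.

The reflections $s_0,\dots,s_r$ generate the semidirect product of $W$ and the coroot lattice. In particular, the translations by multiples of $\xi$ are products of these reflections.

\begin{proposition}\label{prop:equivariance}
The integers $n_i$ in \eqref{eq:Qfun} can be chosen so that the following holds for generic $\ell$.
\begin{enumerate}[label=(\alph*)]
\item A sequence of B\"acklund transformations whose product is a translation preserves the $Q$-functions.
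\item The map $A\mapsto Q$ is defined and is a triangular polynomial bijection onto the tuples of series with constant term $1$.
\item For $i\in I$, the B\"acklund transformation acts on $(\ell,Q)$ by the reflection $s_i$.
\end{enumerate}
\end{proposition}
\begin{proof}
In the principal gauge $e^{gf_i}=1+O(x^{-1})$, so it carries each $\Phi_j^{(k)}$ to the corresponding solution of the new operator. It is a Laurent polynomial in $z^{1/d}$, so it preserves Frobenius exponents modulo $\Z/d$. A translation changes $\widetilde\omega_j(\ell)$ by an element of $\Z/d$. It therefore preserves $\mathcal Q_j$ up to a nonzero constant. Translating by a large multiple of $\xi$ and using Proposition~\ref{prop:WKB}, we obtain (a) and (b).

For $i\in I$, the B\"acklund transformation replaces $\mathcal Q_{j,1}$ by $\mathcal Q_{j,s_i}$. This is a change only for $j$ in the orbit $i$. It remains to derive \eqref{eq:QQ}.

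Let $j\in J_k$ lie in the orbit $i$. For $l\notin J_k$ we may take $\Phi_l^{(k)}=\Phi_l^{(k-1)}$, and this includes all neighbors of $j$ by Lemma~\ref{lem:walls}. For the chamber of $\Sigma_{k-1}$, the vectors $\psi_j^{(k-1)}$ and $\psi_j^{(k)}$ have weights $\widetilde\omega_j$ and $\widetilde\omega_j-\widetilde\alpha_j$. Let $\mathsf m:\bigwedge^2\widetilde V_j\to\bigotimes_{l\sim j}\widetilde V_l$ be the morphism that is nonzero on the common highest weight. On the wall $k$, the solutions $\mathsf m(\Phi_j^{(k-1)}\wedge\Phi_j^{(k)})$ and $\bigotimes\Phi_l^{(k)}$ have proportional nonzero leading terms, with a strictly subdominant exponential. Hence they are proportional. Uniqueness of Frobenius solutions likewise makes $\chi_{j,1}\wedge\chi_{j,s_i}$ proportional to the pullback of $\bigotimes\chi_l$. Therefore
\begin{equation}\label{eq:det}
 \mathcal Q^{(k)}_{j,1}\mathcal Q^{(k-1)}_{j,s_i}-\mathcal Q^{(k-1)}_{j,1}\mathcal Q^{(k)}_{j,s_i}
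 \ \propto\ \prod_{l\sim j}\mathcal Q^{(k)}_{l,1}.
\end{equation}

The substitution $z\mapsto e^{2\pi i}z$ at fixed $a$, combined with $\sigma$, is a symmetry of $\D$. It gives
\[
 \mathcal Q^{(k+2)}_{\sigma j,w}(u)=C\,e^{2\pi i(w\widetilde\omega_j)(\ell)}\,\mathcal Q^{(k)}_{j,w}(q^2u).
\]
After $d_i$ steps we return to the vertex $j$, with a constant that does not depend on $w$. Indeed, the leading coefficients of the $\chi_{j,w}$ lie in the ${}^L\g$-module generated by the highest-weight covector, on which $\sigma^{d_i}$ acts trivially. Since $d_i\widetilde\alpha_j(\ell)=(\alpha_i,\ell)$, the two phases have ratio $\zeta^2$.

Each $\Phi_j$ stays the same on a run of $2d_i$ consecutive sectors. If the middle wall of the run has index $k'$, the normalized $\mathcal Q_{j,1}$ on this run is $R_i(q^{k'}u)$, where $R_i$ depends only on the orbit. Thus the left side of \eqref{eq:det} is proportional to the left side of \eqref{eq:QQ} for $R_i$, evaluated at $q^ku$.

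A neighbor in the orbit $i'$ contributes $R_{i'}(q^{k'}u)$ with $|k'-k|<d_{i'}$. If $d_{i'}=1$, then $k'=k$. If $d_i=1$ and $d_{i'}=d$, the $d$ neighbors give distinct values of $k'$ of the same parity. These values of $k'-k$ are $\pm1$ for $d=2$, and $0,\pm2$ for $d=3$. If $d_i=d_{i'}=2$, the offset $k'-k\in\{0,\pm1\}$ changes sign when $i$ and $i'$ are interchanged. The Dynkin diagram is a tree, so these last offsets can be removed by multiplying the argument of each $R_i$ by a power of $q$. This defines the $n_i$ and gives \eqref{eq:QQ} up to a constant, which is fixed at $u=0$.
\end{proof}

\section{The tau function}

In this section we encode a formal oper by a vector in the basic representation of ${}^L\widehat\g$. Near a resonance this vector has a pole whose order does not depend on the power of $a$.

\subsection{Dressing}

Let $\widehat N_-$ be the negative pro-unipotent group of ${}^L\widehat\g$, and put
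\[
 \D_0=D+z\partial_z+\rho/H+\widehat e .
\]
In the principal gauge this is $D+z\partial_z+x\Lambda$. We say that a series $X(a)$ has \emph{degree $s$} if its coefficient of $a^n$ is a polynomial of degree at most $s$ in $\ell$ and the $A_k$, homogeneous of weight $n$ when $A_k$ has weight $k$. For example, $v_j$ has degree $m_j$.

\begin{lemma}\label{lem:dressing}
There is a unique $\W\in\widehat N_-[[a]]$ with $\W\D_0\W^{-1}\equiv\D$ modulo $\delta$. The components of $\log\W$ in principal degree $-j$ have degree $2j$.
\end{lemma}
\begin{proof}
We work modulo $\delta$. Successive gauge transformations remove the image of $\ad\widehat e$ and take $\D$ to $\D_0+\sum_{j\ge1}u_j(a)$, with $u_j\in\ker\ad\widehat e$ of principal degree $-j$. The $j$th transformation has degree $j$, and $u_j$ has degree $j+1$. The kernel is abelian and $D-j/H$ is invertible, so a further transformation with values in the kernel removes all $u_j$. If $\W$ centralizes $\D_0$, the first nonzero component of $\log\W$ lies in this kernel and is annihilated by $D-j/H$. This proves uniqueness.
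\end{proof}

Let $L$ be the integrable irreducible module with highest weight $\varpi$, where $\varpi(\delta)=1$ and $\varpi$ vanishes on $\gh$ and $z\partial_z$. We write $|0\rangle$ for its highest-weight vector and $\langle0|$ for the dual covector. We lift $\D$ to $\widehat\D=\W\D_0\W^{-1}$. If $\log\W=\sum\mathsf w_if_i+\cdots$, the part of $\widehat\D$ in principal degree zero is $D+z\partial_z+\rho/H-\sum\mathsf w_i\alpha_i$.

\begin{definition}
The \emph{tau function} $\tau_0(a)$ and the \emph{tau vector} $\Omega(a)$ are defined by
\[
 D\log\tau_0=\mathsf w_0-\mathsf w_0(0),\qquad \tau_0(0)=1,\qquad
 \Omega=\tau_0\,\W^{-1}|0\rangle .
\]
\end{definition}

The vector $a^{\mathsf w_0(0)/\kappa}\tau_0|0\rangle$ is a solution of $\widehat\D$, and $\tau_0=\langle0|\Omega\rangle$. A B\"acklund transformation replaces $\W$ by $e^{gf_i}\W$. For $i\in I$ it does not change $\Omega$. We denote by $\W^c\in N_-[[a]]\W$ the dressing of the canonical form \eqref{eq:oper}; its logarithm obeys the same degree bounds.

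\begin{lemma}\label{lem:tau}
The components of $v$ and $\log\W^c$ are differential polynomials in the components of $\Omega/\tau_0$. Moreover,
\begin{equation}\label{eq:v1}
 v_1=\tfrac12(\ell,\ell)+(1-HD)D\log\tau_0 .
\end{equation}
\end{lemma}
\begin{proof}
Write $\W=n\W_1$, where $n\in N_-[[a]]$ and $\log\W_1$ involves only negative powers of $z$. Then $\Omega/\tau_0=\W_1^{-1}|0\rangle$. The map $X\mapsto X|0\rangle$ is injective on negative loops. By induction on the principal degree, the components of $\log\W_1$ are polynomials in those of $\Omega/\tau_0$. The Drinfeld--Sokolov reduction of $\W_1\D_0\W_1^{-1}$ gives $v$ and $\W^c$.

For an operator $D+X$, the degree-zero part of $(X,X)/2$ changes under dressing by $-D\sum d_i\mathsf w_i$. For the canonical form, the degree-zero part of $X$ is $z\partial_z-\mathsf w_0\delta$. The quadratic expression is then $v_1-\mathsf w_0$. Pairing the degree-zero part with $Hz\partial_z+\rho$ gives $\sum d_i\mathsf w_i=H\mathsf w_0+\mathrm{const}$. Hence $v_1-(1-HD)\mathsf w_0$ is constant.
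\end{proof}

\subsection{Behavior near a resonance}

By Proposition~\ref{prop:equivariance}(b), the coefficients of $\Omega$ at momentum $\ell_t$ are polynomials in the $Q_{i,k}$ with coefficients meromorphic in $t$. Fix a point $t_*$. We call such a polynomial \emph{regular} if its coefficients are holomorphic at $t_*$.

\begin{proposition}\label{prop:local}
The tau vector is regular unless $\ell_{t_*}$ has a resonance $(\alpha,n,m)$ with $\alpha<0$ and $m\ge1$. In that case
\begin{equation}\label{eq:local}
 \Omega=\sum_{k=0}^m\Bigl(\frac{o\,a^n}{t-t_*}\Bigr)^k\Omega^{(k)}(a),
\end{equation}
where $o$ and the $\Omega^{(k)}$ are regular. The vector $\Omega^{(1)}(0)$ does not depend on $Q$ and is nonzero at $t_*$. If $m=1$, its $\langle0|$-component is nonzero at $t_*$. Furthermore, $\W=B\W'$, where $\W'$ is regular and $B$ is a finite product of factors $e^{gf_i}$.
\end{proposition}
\begin{proof}
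By Proposition~\ref{prop:WKB}, the Miura operator with the given $Q$-functions and momentum $\ell_{t+M}$ is regular to any fixed order in $a$ when the integer $M$ is large. We return to smaller $M$ along a reduced word for the translation, which preserves $Q$. If $t_*$ is not resonant, no step has a pole.

Otherwise, the resonance of $\ell_{t_*+M}$ corresponds to the real root
\[
 \beta_M=\alpha-\bigl(m+M(\alpha,\xi)\bigr)\delta,\qquad
 (\beta_M,z\partial_z+\ell_{t_*+M})+n\kappa d_\alpha=0 .
\]
Each step reflects this root. By \eqref{eq:Riccati}, a step can have a pole only if it takes the root from positive to negative. Along a reduced word a root changes sign at most once. If $\alpha>0$, then $\beta_M$ is negative for large $M$, and no step has a pole.

Let $\alpha<0$, and fix $M\ge0$ with $\beta_M$ positive. The same argument shows that the operator $\widehat\D'$ at momentum $\ell_{t+M}$ and its dressing $\W'$ are regular to all orders. We have $\W=B\W'$, where $B$ corresponds to a word $w$ for the translation by $-M\xi$. Let $\widehat\ell'$ be the constant Cartan term of $\widehat\D'$, and put $\mu=w^{-1}\varpi$. Then
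\[
 \Omega=\W'^{-1}\Xi,\qquad \Xi=\tau_0B^{-1}|0\rangle,
\]
and $a^{-\mu(\widehat\ell')/\kappa}\,\Xi$ is a solution of $\widehat\D'$. It lies in a finite-dimensional submodule of $L$ for the positive Borel subalgebra, so only finitely many roots occur below.

We reduce $\widehat\D'$ to normal form inside this Borel subalgebra. First we remove the nonconstant Cartan terms, and then the other terms in order of height. Removing $a^k$ times a root vector requires division by $k\kappa$ plus the value of the root on $\widehat\ell'$. At $t_*$ this number vanishes only for $k=n$ and the root attached to $\beta_M$. Denote that divisor by $\varepsilon$ and the root vector by $E$. We obtain a regular invertible $Y(a)$, with $Y(0)$ independent of $Q$, such that
\[
 Y^{-1}\widehat\D'Y=D+\widehat\ell'+o'a^nE .
\]
For generic $t$, distinct weights of $L$ take values on $\widehat\ell'$ that are distinct modulo $\kappa\Z$. The extremal weight $\mu$ has multiplicity one, with weight vector $v_\mu$. Hence
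\[
 \Xi=C(t)\,Y\exp(-o'a^nE/\varepsilon)\,v_\mu .
\]
At $a=0$ this reads $B(0)^{-1}|0\rangle=C(t)Y(0)v_\mu$. The left side is holomorphic, since $g(0)=\ell^i$ at each step, and its $\langle0|$-component is $1$. Thus $C(t)$ is holomorphic and nonzero at $t_*$.

Finally, $\mu(\beta_M)=\varpi(\alpha-m\delta)=-m$. Since $v_\mu$ is extremal, $Ev_\mu=0$ if $m\le0$. If $m\ge1$, then $E^mv_\mu\ne0$ and $E^{m+1}v_\mu=0$. As $\varepsilon$ is a nonzero multiple of $t-t_*$, this proves \eqref{eq:local} and the assertion on $\Omega^{(1)}(0)$. For $m=1$, the vector $Ev_\mu$ is again extremal. The argument at $a=0$, applied to a word for its weight, gives $\langle0|Y(0)Ev_\mu\rangle\ne0$.
\end{proof}

\section{Reconstruction of the oper}

We now fix a generic $\ell$ and a level $N$, and substitute the Baxter operators on $\F_N$ at momentum $\ell_t$ for the $Q$-functions. The coefficients of $A$, $v$, $\Omega$, and $\W^c$ become commuting matrices depending on $t$. We show that they are rational in $t$, then that $\tau$ is a polynomial, and finally that its degree is $N$.

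\subsection{Rationality in the momentum}

By Lemma~\ref{lem:opposite} and Proposition~\ref{prop:equivariance}(c), the data $(\ell_t,Q)$ and $(w_0\ell_t,Q^-)$ give the same $\Omega$. We may use either description, and $w_0\ell_t=w_0\ell-t\xi$.

\begin{lemma}\label{lem:poles}
The tau vector is holomorphic in $t$ away from the Kac points. At a Kac point $(\alpha,n,m)$ it has the form \eqref{eq:local}, with commuting holomorphic matrix coefficients and
\[
 \operatorname{rank}o(t_*)\le\mathsf P(N-nm).
\]
\end{lemma}
\begin{proof}
At a nonresonant point we apply Propositions~\ref{prop:residue} and~\ref{prop:local}. At a resonance we may assume $\alpha<0$, after exchanging the two descriptions. Then $Q$ is holomorphic, and only the case $m\ge1$ remains. By \eqref{eq:local}, the coefficient of $a^n$ in $\Omega$ has residue $o(t_*)$ times a nonzero numerical vector.

In the second description the resonant root is $w_0\alpha>0$. So this coefficient is a regular polynomial in the $Q^-_{i,k}$, $k\le n$, and is linear in the $Q^-_{i,n}$. Proposition~\ref{prop:residue} now bounds the rank of $o(t_*)$. If $nm>N$, then $o(t_*)=0$, and \eqref{eq:local} is holomorphic.
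\end{proof}

\begin{proposition}\label{prop:rational}
The coefficients of $\Omega$ are rational in $t$. Let $X=\sum X_na^n$ be $\log\tau_0$, $v_j$, or a component of $\Omega/\tau_0$ or $\log\W^c$, and let $s$ be its degree. Then, as $t\to\infty$,
\begin{equation}\label{eq:decay}
 X_n^{\vac}=t^{s-hn}\bigl(\mathrm{const}+o(1)\bigr),\qquad
 X_n-X_n^{\vac}=t^{s-2-hn}\bigl(\Gamma(M)+o(1)\bigr).
\end{equation}
The constant and the endomorphism $M$ depend on $X$ and $n$, but not on $\ell$ or $N$.
\end{proposition}
\begin{proof}
We apply the inverse of the polynomial map $\Theta$ of Proposition~\ref{prop:WKB} to the estimates of Proposition~\ref{prop:quantum-large}. In a sector around the positive axis, $t^{hk-1}A_k^{\vac}$ converges, and
\[
 A_k-A_k^{\vac}=t^{-1-hk}\bigl(\Gamma(M)+o(1)\bigr)
\]
componentwise, since $\Gamma$ is linear. This gives \eqref{eq:decay} in that sector. The description by $Q^-$ gives polynomial bounds in a sector around the negative axis.

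The transfer matrices are entire of exponential type in $t$. By Lemmas~\ref{lem:qMiura} and~\ref{lem:solutions}, the coefficients of $\Omega$ are therefore meromorphic of order at most one. They have finitely many poles by Lemma~\ref{lem:poles}. The two remaining sectors have opening less than $\pi$, so the Phragm\'en--Lindel\"of theorem gives polynomial growth everywhere. The coefficients are thus rational, and \eqref{eq:decay} holds in all directions.
\end{proof}

At level zero there are no Kac points, so the coefficients are polynomials in $t$. Since $m_j<h$ for $j<r$, \eqref{eq:decay} gives
\[
 v^{\vac}=v(0)+c\,a\,p_r,
\]
with $c$ independent of $\ell$. We have $c\ne0$, since otherwise $Q^{\vac}=1$, contrary to $\mathsf f_{1,1}\ne0$. Similarly $\log\tau_0^{\vac}$ is a constant multiple of $a$, and is zero unless $h=2$. We put $\tau=\tau_0/\tau_0^{\vac}$ and divide $\Omega$ by the same factor. Lemma~\ref{lem:poles} is unaffected, and
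\begin{equation}\label{eq:logtau}
 [\log\tau]_n=t^{-hn}\bigl(\Gamma(M_n)+o(1)\bigr).
\end{equation}

\subsection{Polynomiality and the level}

\begin{proposition}\label{prop:polynomial}
The series $\tau$ is a polynomial in $a$. For each component $X$ of $v$ or $\log\W^c$, the series $\tau^KX$ is a polynomial for some $K$. In a finite-dimensional representation of $\tg$, one $K$ works for all entries of all coefficients of $\W^c$ as a series in $z^{-1/d}$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:tau}, for large $K$ the series $\tau^KX$ is a homogeneous differential polynomial of degree $K$ in the components of $\Omega$. At a Kac point it is therefore a polynomial of degree at most $Km$ in $o/(t-t_*)$, with holomorphic coefficients. So the total number of poles of $[\tau^KX]_n$ is bounded independently of $n$. By \eqref{eq:decay} and \eqref{eq:logtau}, this rational function is $O(t^{s-hn})$. It vanishes for large $n$. The case $X=1$, $K=1$ gives the first assertion.

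For the last assertion, Proposition~\ref{prop:local} shows that near a Kac point $\W^c\W'^{-1}$ is a polynomial in $z^{-1/d}$. Its finitely many coefficients are linear combinations, with holomorphic coefficients, of finitely many coefficients of $\W^c$. For one value of $K$, the series $\tau^K\W^c\W'^{-1}$, and hence $\tau^K\W^c$, therefore has poles of bounded order. There are finitely many Kac points, and the same argument applies.
\end{proof}

The joint eigenvalues of our commuting rational matrices form $\mathsf P(N)$ branches of algebraic functions of $t$, counted with multiplicity. For a branch $\nu$, let $N_\nu$ be the degree of the polynomial $\tau_\nu$, and $c_\nu(t)$ its leading coefficient. Near a Kac point, put
\[
 \mathsf o_\nu=\max\bigl(1,|o_\nu/(t-t_*)|\bigr).
\]

\begin{lemma}\label{lem:count}
Suppose that $N_\nu\ge N$ for all $\nu$. Then $N_\nu=N$ for all $\nu$. The function $|c_\nu|$ is comparable to $\mathsf o_\nu^m$ near a Kac point, to $|t|^{-hN}$ at infinity, and to $1$ near every other point. The product
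\[
 \prod_\nu c_\nu\cdot\prod_{\alpha\in\Delta}\prod_{n,m\ge1}\bigl((\alpha,\ell_t)+n\kappa d_\alpha-m\bigr)^{m\mathsf P(N-nm)}
\]
is a nonzero constant, independent of $t$ and $\ell$.
\end{lemma}
\begin{proof}
The function $\prod c_\nu$ is rational and nonzero. By \eqref{eq:logtau}, $c_\nu=O(t^{-hN_\nu})$. At a Kac point, $|c_\nu|\le C\mathsf o_\nu^m$ by \eqref{eq:local}. Every minor of $o/(t-t_*)$ has a pole of order at most $\operatorname{rank}o(t_*)$. The same holds for the coefficients of its characteristic polynomial, so
\[
 \prod_\nu\mathsf o_\nu\le C|t-t_*|^{-\mathsf P(N-nm)} .
\]
Counting the zeros and poles of $\prod c_\nu$ gives
\[
 h\sum_\nu N_\nu\le|\Delta|\sum_{n,m\ge1}m\,\mathsf P(N-nm)=hN\,\mathsf P(N).
\]
The equality uses $|\Delta|=rh$ and the logarithmic derivative of $\sum\mathsf P(N)y^N=\prod(1-y^m)^{-r}$. Under the hypothesis, every inequality in this count is an equality. In particular, $\prod c_\nu$ has no finite zeros, and each factor attains its upper bound up to a constant. The value of the displayed product is determined by the limit \eqref{eq:logtau}, which does not depend on $\ell$.
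\end{proof}

\begin{proposition}\label{prop:level}
Every branch has $N_\nu=N$. If $X$ is as in Proposition~\ref{prop:polynomial} and has degree $s$, then $X_\nu=O(a^{s/h})$ as $a\to\infty$. The difference $v_\nu-v^{\vac}$ is bounded at infinity.
\end{proposition}
\begin{proof}
\emph{Level one.} Suppose that $\tau_\nu=1$ on some branch, and hence on all its continuations. All Kac points have $n=m=1$. By the statement on $\langle0|\Omega^{(1)}(0)\rangle$ in Proposition~\ref{prop:local}, $o_\nu/(t-t_*)$ is bounded near each of them. The coefficients of $v_\nu-v^{\vac}$ are then bounded near every finite $t$, and they tend to zero at infinity by \eqref{eq:decay}. Hence they vanish, and $Q_\nu=Q^{\vac}$. This contradicts the invertibility of $M_{1,1}$. So $N_\nu\ge1$, and Lemma~\ref{lem:count} applies.

\emph{Arbitrary level.} On $\F_1=\gh$ we have $\Gamma(M_n)=M_n$. The endomorphisms $M_n$ in \eqref{eq:logtau} therefore commute, and we make them triangular in one basis of $\gh$. At level one, the limit of $\tau(t^ha)$ is then triangular. By Lemma~\ref{lem:count}, its diagonal entries $\tau^{(1)},\dots,\tau^{(r)}$ are polynomials of degree exactly one.

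In the corresponding monomial basis of $\F_N$, the operators $\Gamma(M_n)$ are triangular too. The limit of $\tau(t^ha)$ has diagonal entries $\prod_k(\tau^{(k)})^{N_k}$, where $N_k$ is the level carried by the $k$th basis direction and $\sum N_k=N$. Its coefficient of $a^N$ is invertible. Thus $N_\nu\ge N$, and Lemma~\ref{lem:count} gives equality.

\emph{Growth at infinity.} The algebraic function $c_\nu^{-K}[\tau_\nu^KX_\nu]_n$ is bounded near every finite $t$. Indeed, at a Kac point its numerator is $O(\mathsf o_\nu^{Km})$, and Lemma~\ref{lem:count} applies to the denominator. At infinity it is $O(t^{s-hn+hNK})$. It therefore vanishes for $n>NK+s/h$. For $v_j-v_j^{\vac}$, \eqref{eq:decay} allows us to take $s=m_j-2<h$.
\end{proof}

\subsection{Monodromy and convergence}

We now set $t=0$, which is not a Kac point, and apply a joint eigenvalue of the Baxter operators to all coefficients. We obtain a formal oper with these $Q$-functions. By Propositions~\ref{prop:polynomial} and~\ref{prop:level}, Lemma~\ref{lem:count}, and \eqref{eq:v1}, it satisfies conditions (a) and (b) of Definition~\ref{def:KdV}. Note that, by \eqref{eq:v1}, every zero of $\tau$ is a pole of $v_1$.

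\begin{proposition}\label{prop:monodromy}
The monodromy of $\mathcal L$ around each zero $a_0$ of $\tau$ is trivial for every $u\ne0$.
\end{proposition}
\begin{proof}
We work in a finite-dimensional representation, in the coordinate $s=a-a_0$, with $z^{1/d}=\lambda a^{1/(d\kappa)}$. The operator $\D_0$ is regular at $s=0$ and has a fundamental solution over $\C[\lambda][[s]]$. The coefficients of $\W^c$ have poles of uniformly bounded order at $s=0$ by Proposition~\ref{prop:polynomial}. Thus $\W^c$ is an invertible matrix over $\mathbb K((s))$, where $\mathbb K=\C((\lambda^{-1}))$, and $\mathcal L$ has a fundamental solution over this field.

A sufficiently long truncation of that solution is a gauge transformation, Laurent polynomial in $s$, that makes $\mathcal L$ regular at $s=0$. Its coefficients, together with the inverse of the leading coefficient of its determinant, generate a finitely generated $\C[\lambda]$-subalgebra of $\mathbb K$. This algebra specializes to $\C$ over all but finitely many values of $\lambda$. For these values the monodromy is trivial. It is entire in $\lambda$, so it is trivial for all values.
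\end{proof}

\begin{proposition}\label{prop:convergence}
For $u\ne0$, the equation $\mathcal L\Phi=0$ has a solution equal to $(\psi_j^{(0)}+o(1))e^{-H\nu_j^{(0)}x}$ at infinity in $\Sigma_0$, in the principal gauge. Its pairing with $\chi_j$ extends to an entire function of $u$ with Taylor series $\mathcal Q_j(u)$.
\end{proposition}
\begin{proof}
Put $\varrho=(1+|a|)^{2/h}/|x|$. Since $2\kappa H<h$, it is bounded by a negative power of $|x|$ for bounded $u$ and large $x$. Let $\W^J$ be the exponential of the part of $\log\W^c$ in principal degrees at least $-J$. By Proposition~\ref{prop:level}, the component of degree $-k$ is $O(\varrho^k)$ in the principal gauge, as long as $a$ stays away from the zeros of $\tau$. Under the same condition,
\[
 (\W^J)^{-1}\mathcal L\,\W^J=\D_0+O(|x|\varrho^{J+1}).
\]
Consider a half-line $x+e^{i\varphi}\R_+$, $0<\varphi<\pi/H$, on which $a$ stays away from these zeros. For large $J$, the Volterra equation on it gives the subdominant solution
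\begin{equation}\label{eq:uniform}
 \Phi=\W^J\bigl(\psi_j^{(0)}+O(x^{-J'})\bigr)e^{-H\nu_j^{(0)}x},
\end{equation}
where $J'\to\infty$ with $J$. For fixed $u\ne0$ all distant half-lines are admissible, and they give the same solution. By Proposition~\ref{prop:monodromy}, its continuation does not depend on how the path passes the singular points. It is holomorphic in $u\ne0$.

Now let $x$ be large in $\Sigma_0$ and $0<|a|\le\epsilon$, with $\epsilon$ small. The singular points are then much farther out than $x$. Among $N+1$ fixed directions $\varphi$, each zero of $\tau$ can be approached along at most one. One direction is therefore admissible, with uniform constants. Thus \eqref{eq:uniform} holds uniformly for $0<|a|\le\epsilon$, and $\Phi$ is holomorphic at $a=0$. By Cauchy's formula, its Taylor coefficients in $a$ have the expansions of Lemma~\ref{lem:solutions}. They are therefore the coefficients of $\Phi_j^{(0)}$, transported to the canonical gauge.

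The series $\chi_j$ converges for small $a$ and $z$, because the divisors in its recursion grow linearly with the order. The pairing is thus holomorphic for all $u$ and has the asserted Taylor series.
\end{proof}

\begin{proof}[Completion of the proofs of Theorems~\ref{thm:main} and~\ref{thm:product}]
Existence and uniqueness of the formal oper follow from Proposition~\ref{prop:equivariance}(b), since every formal oper has a Miura form. Propositions~\ref{prop:polynomial}--\ref{prop:monodromy} show that it is a KdV oper of level $N$. Proposition~\ref{prop:convergence} identifies the eigenvalues with its entire connection coefficients. Finally, $\prod_ka_{\nu,k}=(-1)^N/c_\nu$, so Theorem~\ref{thm:product} is the last assertion of Lemma~\ref{lem:count} at $t=0$.
\end{proof}

\end{document}
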